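# On Tapered Cuts and the Optimal Temperature Exponent in the Thermal Area Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the power of the inverse temperature $\beta$ in the area law for Gibbs states of quantum lattice systems. For bounded finite-range interactions in any dimension, and $\beta\ge1$, the mutual information between an arbitrary region $A$ and its complement is at most $C\sqrt\beta\,|\partial A|$. Conversely, there are spin chains of fixed local dimension for which it is at least $c\sqrt\beta\,(\log\beta)^{-7/2}$. This settles a problem left open by Kuwahara, Alhambra and Anshu [Phys. Rev. X 11 (2021) 011047], who placed the optimal exponent between $1/5$ and $2/3$. The upper bound extends to the Rényi entanglement entropies of the canonical purification. As an application, Gibbs states of chains of length $\ell$ have matrix product approximations of polynomial bond dimension for $\beta$ up to $(\log\ell)^2$.

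*Keywords:* area law, Gibbs state, mutual information, Schmidt coefficients, matrix product operator.

## 1. Introduction and overview

Area laws bound the correlations between a region and its surroundings by the size of the boundary between them. They are the main theoretical justification for tensor network computations in quantum statistical mechanics. For Gibbs states, Wolf, Verstraete, Hastings and Cirac [15] proved that the mutual information satisfies $I(A:B)\le C\beta|\partial A|$.

Kuwahara, Alhambra and Anshu [11] discovered that $\beta$ can be replaced by $\beta^{2/3}$, up to logarithms, and raised the problem of finding the smallest admissible exponent. A construction of Gottesman and Hastings [7] shows that this exponent is at least $1/5$. In this paper we prove that it is $1/2$.

### 1.1. The main ideas and where they come from

The first idea is taken from the work of Chandler-Wilde, Chonchaiya and Lindner [5] on spectral inclusion sets. They group a band matrix into tridiagonal form, multiply an approximate eigenvector by a window $(w_j)$, and select the position of the window by averaging. Their penalty for truncation is governed by $\sum_j(w_{j+1}-w_j)^2$, so a gradual window is much cheaper than a sharp cut-off.

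We carry this plan over to Gibbs states. The bound $\beta|\partial A|$ is the penalty for a sharp cut. We replace the indicator function of $A$ by a ramp with $m$ steps of height $1/m$, whose level sets put the Hamiltonian into tridiagonal form. The sites in the ramp contribute at most $Cm|\partial A|$ to the entropy. If the penalty is again quadratic in the increments, then
$$
I(A:B)\ \le\ C\Big(m+\beta\cdot m\cdot\frac1{m^2}\Big)|\partial A|,\tag{1.1}
$$
and we may take $m\approx\sqrt\beta$.

Entropy is not a quadratic form, so (1.1) does not follow from the estimates in [5]. Three further steps supply the proof.

* Across a ramp with $m$ steps, imaginary time evolution factorises into $m+1$ Hilbert–Schmidt operators, and this controls the sum of its Schmidt coefficients to the power $2/(m+1)$. The use of many neighbouring cuts goes back to Arad, Kitaev, Landau and Vazirani [2]. The factorisation replaces their counting of Schmidt ranks and loses no logarithms.
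* We expand a long evolution in Chebyshev polynomials of a short one, using Carne's random walk formula [4]. Such an expansion is also central to [11].
* We start the evolution from a product state built from the Schmidt decomposition that we are trying to estimate. The unknown entropy then appears on both sides of an inequality, with coefficient $1/2$ on the right. This bootstrap, similar in spirit to the ground state argument of [2], is what takes the exponent below $2/3$.

For the lower bound we simulate an exchange Hamiltonian of large local dimension by many Feynman–Kitaev clocks [10, 1] running in parallel.

### 1.2. How the paper is organised

After fixing notation in §1.3 we state the results in §1.4. A first example in §1.5 explains the exponent $1/2$, and §1.6 discusses earlier work. Section 2 collects facts about Schmidt coefficients. Section 3 treats tridiagonal Hamiltonians. In §4 we deduce a bound for a general window and then choose the window. The lower bounds are proved in §5, and §6 lists open problems.

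### 1.3. Key notations

**The Hamiltonian.** Let $\Lambda\subset\mathbb Z^\nu$ be a finite box, with a copy of $\mathbb C^d$ at each site. We consider
$$
H=\sum_{x\in\Lambda}h_x,\qquad h_x=h_x^*,\qquad \|h_x\|\le1,\tag{1.2}
$$
where $h_x$ acts on the sites of $\Lambda$ within $\ell^1$-distance $r\ge1$ of $x$. For $\beta>0$ the Gibbs state is $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$.

Given $A\subset\Lambda$, put $B=\Lambda\setminus A$, and let $\partial A$ be the set of nearest-neighbour edges joining $A$ to $B$. The mutual information is $I(A:B)=S(\rho_A)+S(\rho_B)-S(\rho)$, where $S$ is the von Neumann entropy. Logarithms are natural. The positive constants $C,c$ depend at most on $d,r,\nu$.

**Schmidt coefficients.** We write $\|\cdot\|_q$ for the Schatten norms. A vector $X$ in a tensor product $E_1\otimes E_2$ of Hilbert spaces can be viewed as an operator $\overline{E_2}\to E_1$. Its singular values $s_1\ge s_2\ge\dots$ are the *Schmidt coefficients* of $X$, and we put
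$$
M_p(X):=\sum_i s_i^p,\qquad p>0 .
$$
We apply this to operators $X$ on $\mathcal H_A\otimes\mathcal H_B$, taking for $E_1,E_2$ the spaces of operators on the two factors with the Hilbert–Schmidt inner product.

**The canonical purification.** The unit vector $\Omega:=\rho^{1/2}$ is a purification of $\rho$. Its Rényi entanglement entropies are
$$
S_\alpha(A):=\frac{\log M_{2\alpha}(\Omega)}{1-\alpha}\quad(0<\alpha<1),\qquad S_1(A):=-\sum_is_i^2\log s_i^2 .
$$
They are non-increasing in $\alpha$. Partial traces do not increase mutual information, so
$$
I(A:B)\le 2S_1(A).\tag{1.3}
$$
The entanglements of purification and of formation of $\rho$ are at most $S_1(A)$.

### 1.4. The main results

#### 1.4.1. The area law

**Theorem 1.1.** *For every Hamiltonian (1.2), every $A\subset\Lambda$, $\beta>0$ and $0<\alpha\le1$,*
$$
S_\alpha(A)\le C\Big(\sqrt{\beta/\alpha}+1/\alpha\Big)|\partial A| .
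$$
*In particular,*
$$
\boxed{\,I(A:B)\le C\sqrt\beta\,|\partial A|,\qquad \beta\ge1.\,}
$$

No regularity of $A$ is required.

#### 1.4.2. Matrix product approximation

An operator on a chain is a matrix product operator of *bond dimension* at most $R$ if, at each cut of the chain, it has at most $R$ non-zero Schmidt coefficients. The next result follows quickly from Theorem 1.1, and we prove it at once.

**Corollary 1.2.** *Let $\nu=1$, $|\Lambda|=\ell$, $0<\varepsilon\le1$ and $u:=\log(18\ell/\varepsilon^2)$. There is a positive semi-definite $\tilde\rho$, with $\|\rho-\tilde\rho\|_1\le\varepsilon$, whose bond dimension is at most*
$$
\exp\Big(C\big(\sqrt\beta+(\beta u)^{1/3}+\sqrt u\big)\Big).
$$
*This is polynomial in $\ell$ when $\beta\le(\log\ell)^2$ and $1/\varepsilon$ is polynomial in $\ell$.*

*Proof.* At any cut the Schmidt coefficients of $\Omega$ satisfy $s_R^{2\alpha}\le M_{2\alpha}(\Omega)/R$. Hence
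$$
\sum_{i>R}s_i^2\le s_R^{2-2\alpha}M_{2\alpha}(\Omega)\le\big(e^{S_\alpha}/R\big)^{(1-\alpha)/\alpha}.
$$
For $\alpha\le1/2$ this is at most $e^{-u}$ once $\log R\ge S_\alpha+2\alpha u$. Take
$$
\alpha=\min\Big\{\tfrac12,\ \max\big((\beta/u^2)^{1/3},u^{-1/2}\big)\Big\}.
$$
By Theorem 1.1, some $R$ of the stated size is admissible at every cut.

By [14, Lemma 1], there is an $\tilde\Omega$ of bond dimension at most $R$ for which $\|\Omega-\tilde\Omega\|_2^2$ is at most twice the sum of these tails over all cuts. Thus $\|\Omega-\tilde\Omega\|_2\le\varepsilon/3$. The operator $\tilde\rho=\tilde\Omega\tilde\Omega^*$ has bond dimension at most $R^2$, and $\|\rho-\tilde\rho\|_1\le\frac\varepsilon3(2+\frac\varepsilon3)\le\varepsilon$. ∎

#### 1.4.3. Sharpness

**Theorem 1.3.** *Let $d=288$, $r=1$ and $\nu\ge1$. For every sufficiently large $\beta$ there are a box $\Lambda$, a half-box $A$ and a Hamiltonian (1.2) such that*
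$$
\boxed{\,I(A:B)\ge c\,\sqrt\beta\,(\log\beta)^{-7/2}\,|\partial A|.\,}
$$

As in [7], the example depends on the scale. Placing the one-dimensional examples end to end gives a single interaction on the half-line that serves for all large $\beta$, with a cut depending on $\beta$. The same chains also give a lower bound for ground states.

**Theorem 1.4.** *Let $d=288$ and $r=\nu=1$. For every sufficiently small $\delta>0$ there is a frustration-free Hamiltonian (1.2), with a unique ground state and spectral gap at least $\delta$, whose half-chain entanglement entropy is at least $c\,\delta^{-1/2}(\log(1/\delta))^{-3}$.*

### 1.5. A first example explaining the exponent

**Example 1.5 (The exchange chain).** On $(\mathbb C^N)^{\otimes N}$ let $F_{ij}$ exchange the factors $i$ and $j$. Put $F_e:=F_{e,e+1}$ and
$$
K:=\sum_{e=1}^{N-1}(1+F_e).
$$
This is Sutherland's chain [13]. Its kernel is spanned by the totally antisymmetric vector. Index the standard basis by strings of $N$ labels from $\{1,\dots,N\}$, and let $\mathsf s$ be the diagonal operator that counts the distinct labels in a string. We claim that
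$$
\tfrac12N(N-\mathsf s)\ \le\ \sum_{i<j}(1+F_{ij})\ \le\ 2N^3K.\tag{1.4}
$$

For the first inequality, restrict to the invariant subspace of strings whose set of labels is exactly $\Sigma$. Put $E_{xy}=\sum_i|x\rangle\langle y|_i$. On this subspace
$$
N|\Sigma|+2\sum_{i<j}F_{ij}=\sum_{x,y\in\Sigma}E_{yx}^*E_{yx}\ge\sum_{x\in\Sigma}E_{xx}^2\ge N,
$$
which rearranges to the claim.

The second inequality is a standard comparison, as in [6]. The unitary $-F_{ij}$ is a product of operators $-F_e$ in which each $e$ occurs at most twice. Hence $\|(1+F_{ij})\psi\|\le2\sum_e\|(1+F_e)\psi\|$. Since $(1+F)^2=2(1+F)$ for each exchange $F$, the Cauchy–Schwarz inequality gives $1+F_{ij}\le4NK$. Now sum over $i<j$.

The mean energy of the Gibbs state of $K$ is at most $\beta^{-1}\log(N^N)$. By (1.4), almost all labels therefore occur once $\beta\gg N^2\log N$. The two halves of the chain then carry nearly complementary random sets of labels, so they share an amount of information of order $N$, which is roughly $\sqrt\beta$. The defect of this example is that its local dimension grows with $\beta$. We remove it in §5.

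### 1.6. Related work

The upper bound in [11] is of order $\beta^{2/3}|\partial A|$ times a power of $\log(\beta|\partial A|)$, and it too is proved through a purification. Theorem 1.1 lowers the exponent and removes the logarithm. For a single cut, bounds on the sum of the Schmidt coefficients in terms of the interaction strength were developed by Kim and Kuwahara [9]. These correspond to the case $m=1$ of Proposition 3.2.

Molnár, Schuch, Verstraete and Cirac [12] approximate Gibbs states with bond dimension $(\ell/\varepsilon)^{O(\beta)}$. For chains, [11] improves this to $\exp\big(\tilde O(\beta^{2/3}+\sqrt{\beta u})\big)$, where $\tilde O$ hides logarithmic factors. That bound is polynomial for $\beta$ up to about $\log\ell$, and Corollary 1.2 extends the range to $(\log\ell)^2$.

For ground states of chains with gap $\delta$, the entropy is $\tilde O(1/\delta)$ by [2]. The examples of [7] reach $\delta^{-1/4}$ up to logarithms, and Theorem 1.4 raises this to $\delta^{-1/2}$.

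These are the best earlier bounds known to us. We have not been able to compare our results with preprints on this question from 2026.

## 2. Sums of powers of Schmidt coefficients

We use the following facts. The first two follow from the Rotfel'd and Horn inequalities for singular values (see, e.g., [3]).

**(P1)** If $0<p\le1$, then $M_p(X+X')\le M_p(X)+M_p(X')$.

**(P2)** If $X$, viewed as an operator, is a product $K_0K_1\cdots K_m$ of Hilbert–Schmidt operators and $p=2/(m+1)$, then $M_p(X)\le\prod_j\|K_j\|_2^p$.

**(P3)** Let $X\in E_1\otimes E\otimes E_2$, and let $X_e\in E_1\otimes E_2$ be its components in an orthonormal basis $(e)$ of $E$. On whichever side of the cut $E$ is placed,
$$
\max_eM_p(X_e)\le M_p(X)\le\sum_eM_p(X_e),\qquad 0<p\le1.
$$
The left inequality holds because $X_e$ is $X$ composed with a contraction, and the right one is (P1). In particular, moving $E$ across the cut changes $M_p(X)$ by a factor of at most $\dim E$.

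**(P4)** If $q=(1-\theta)p+2\theta$ with $0\le\theta\le1$, then $M_q(X)\le M_p(X)^{1-\theta}M_2(X)^\theta$, by Hölder's inequality.

## 3. The tridiagonal case

In this section the Hilbert space is a product $\mathcal H_0\otimes\dots\otimes\mathcal H_m$ of finite-dimensional *layers*, and
$$
H=\sum_{j=0}^mH_j+\sum_{j=1}^mV_j,\qquad V_j=\sum_av_{j,a}\,P_{j,a}\otimes Q_{j,a}.\tag{3.1}
$$
Here $H_j$ is an arbitrary self-adjoint operator on $\mathcal H_j$, and $V_j$ is self-adjoint. The coefficients $v_{j,a}$ are non-negative, and $P_{j,a}$, $Q_{j,a}$ are contractions on $\mathcal H_{j-1}$, $\mathcal H_j$ respectively. Put
$$
g_j:=\sum_av_{j,a},\qquad G:=\sum_{j=1}^mg_j,\qquad D:=\prod_{j=1}^{m-1}\dim\mathcal H_j,\qquad p:=\frac2{m+1}.
$$

Schmidt coefficients refer to the cut between $\mathcal H_0$ and the other layers. We fix a Hilbert–Schmidt orthonormal basis for the operators on each interior layer, and let $e=e_1\otimes\dots\otimes e_{m-1}$ run over the $D^2$ products of basis elements.

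**Theorem 3.1.** *If $0<\alpha\le1/8$ and $m\ge2/\alpha$, then*
$$
\log M_{2\alpha}(\Omega)\le6+4\log(m+1)+8\log D+\frac{128\,\beta G}{\alpha\,m^2}.
$$

The last term is the quadratic penalty anticipated in (1.1). The proof joins $\Omega$ to the square root of a product state $\sigma$ by the path $\rho^s\sigma^{1/2-s}$, $0\le s\le1/2$. We estimate $M_p$ along this path in §3.1 and choose $\sigma$ in §3.2. In §3.3 we write $\Omega$ as a sum in which the terms that reach far along the path have very small norm.

### 3.1. Factorisation across the layers

**Proposition 3.2.** *Let $\sigma=\sigma_0\otimes\dots\otimes\sigma_m$, where each $\sigma_j$ is an invertible density matrix. Then*
$$
M_p\big(\rho^s\sigma^{1/2-s}\big)\le D^2e^{2ps\beta G},\qquad 0\le s\le\tfrac12 .
$$

*Proof.* Adding constants to the $H_j$ does not change $\rho$, so we may assume that $\operatorname{Tr}e^{-\beta H_j}=1$ for each $j$. Put $t=s\beta$ and $Z=\operatorname{Tr}e^{-\beta H}$. Since $\|\sum_jV_j\|\le G$, we have $Z\ge e^{-\beta G}$. Thus
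$$
\rho^s=Z^{-s}e^{-tH},\qquad Z^{-s}\le e^{tG}.\tag{3.2}
$$

A *history* $\omega_j$ at the $j$th cut is a finite list $(t_1,a_1),\dots,(t_k,a_k)$, with $k\ge0$ and $0<t_1<\dots<t_k<t$. Give the set of histories the measure $\mu_j$ with density $\prod_iv_{j,a_i}\,dt_i$. Its total mass is $e^{tg_j}$.

Expand $e^{-tH}$ in the Dyson series for the perturbation $\sum_jV_j$, and sort the insertions by the cut to which they belong. This gives
$$
e^{-tH}=\int R_0(\omega_1)\otimes R_1(\omega_1,\omega_2)\otimes\dots\otimes R_m(\omega_m)\,d\mu_1(\omega_1)\cdots d\mu_m(\omega_m).
$$
Here $R_j$ is a time-ordered product on $\mathcal H_j$. It contains a contraction $-Q_{j,a}$ for each entry of $\omega_j$ and a contraction $P_{j+1,a}$ for each entry of $\omega_{j+1}$. These alternate with factors $e^{-\tau H_j}$ whose durations $\tau$ add up to $t$.

We have $\|e^{-\tau H_j}\|_{\beta/\tau}=1$ and $\|\sigma_j^{1/2-s}\|_{1/(1/2-s)}=1$. The reciprocals of these exponents add up to $1/2$. By Hölder's inequality, $W_j:=R_j\sigma_j^{1/2-s}$ satisfies $\|W_j\|_2\le1$.

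Fix $e$. The component $(e^{-tH}\sigma^{1/2-s})_e$ equals
$$
\int W_0(\omega_1)\otimes W_m(\omega_m)\prod_{j=1}^{m-1}\big\langle e_j,W_j(\omega_j,\omega_{j+1})\big\rangle\,d\mu_1\cdots d\mu_m .
$$
Viewed as an operator, this is a product $K_0\cdots K_m$ of integral operators passing through the spaces $L^2(\mu_j)$. Their kernels are $W_0$, the scalar functions $\langle e_j,W_j\rangle$, and $W_m$. Each kernel has norm at most one pointwise. Hence, with $g_0=g_{m+1}=0$,
$$
\|K_j\|_2\le e^{t(g_j+g_{j+1})/2},\qquad\prod_j\|K_j\|_2\le e^{tG}.
$$
By (P2) and (3.2), every component of $\rho^s\sigma^{1/2-s}$ has $M_p\le e^{2ptG}$. Now apply (P3). ∎

### 3.2. Choosing the product state

**Lemma 3.3.** *There is a $\sigma$ as in Proposition 3.2 such that $\|\rho\sigma^{-1/2}\|_2^2\le D^9M_{1/2}(\Omega)^4$.*

*Proof.* Take Schmidt decompositions of the components $\Omega_e$, so that
$$
\Omega=\sum_{e,i}s_{e,i}\,A_{e,i}\otimes e\otimes B_{e,i},\qquad s_{e,i}>0,\quad\|A_{e,i}\|_2=\|B_{e,i}\|_2=1 .
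$$
By (P3), $M:=\sum_{e,i}s_{e,i}^{1/2}\le D^2M_{1/2}(\Omega)$. Put $q_{e,i}=s_{e,i}^{1/2}/M$ and
$$
\sigma_0=\sum_{e,i}q_{e,i}A_{e,i}^*A_{e,i},\qquad\sigma_m=\sum_{e,i}q_{e,i}B_{e,i}^*B_{e,i}.
$$
On each interior layer let $\sigma_j$ be the normalised identity. All these operators are density matrices.

A vector in the kernel of $\sigma_0$ is annihilated by every $A_{e,i}$. Since $\Omega$ is invertible, such a vector is zero. So $\sigma_0$ is invertible, and likewise $\sigma_m$.

From $q_{e,i}A_{e,i}^*A_{e,i}\le\sigma_0$ we get $\|A_{e,i}\sigma_0^{-1/2}\|\le q_{e,i}^{-1/2}$. The corresponding bound holds for $B_{e,i}$, and $\|e\|\le1$. Therefore
$$
\|\Omega\sigma^{-1/2}\|\le\sqrt D\sum_{e,i}s_{e,i}/q_{e,i}=\sqrt D\,M^2 .
$$
Finally, $\|\rho\sigma^{-1/2}\|_2\le\|\Omega\|_2\,\|\Omega\sigma^{-1/2}\|$ and $\|\Omega\|_2=1$. ∎

### 3.3. Proof of Theorem 3.1

Let $T_k$ be the Chebyshev polynomials. Fix $n\ge1$, and let $\pi_k$ be the probability that a sum of $n$ independent uniform signs has modulus $k$. Hoeffding's inequality [8] gives $\pi_k\le2e^{-k^2/(2n)}$.

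**Lemma 3.4.** *For $y\ge0$,*
$$
y^n=\sum_{k=0}^n\pi_kT_k(y)\qquad\text{and}\qquad\big(\pi_kT_k(y)\big)^2\le\pi_k(1+y^{4n}).
$$

*Proof.* For $y=\cosh x$ the identity is the binomial expansion of $(\cosh x)^n$. Being polynomial, it holds for all $y$.

The inequality is clear when $y\le1$, since then $|T_k(y)|\le1$. If $y=\cosh x>1$, then
$$
\pi_k\cosh^2(kx)\le\pi_k\cosh(2kx)\le(\cosh2x)^n=(2y^2-1)^n\le y^{4n}.\qquad∎
$$

*Proof of Theorem 3.1.* Put $\Phi=\log M_{2\alpha}(\Omega)$, which is finite and non-negative. The Schmidt coefficients of $\Omega$ are at most one, so $M_{1/2}(\Omega)\le e^\Phi$.

Take $\sigma$ from Lemma 3.3, and put $n=\lfloor\beta G\rfloor+1$ and $\xi=\sigma^{1/2}$. On the Hilbert–Schmidt space define the positive operator
$$
Y:\ X\mapsto\rho^{1/(2n)}X\sigma^{-1/(2n)}.
$$
Then $\|\xi\|_2=1$, $Y^n\xi=\Omega$ and $Y^{2n}\xi=\rho\sigma^{-1/2}$. By Lemma 3.4,
$$
\Omega=\sum_{k=0}^n\Omega^{(k)},\qquad\Omega^{(k)}:=\pi_kT_k(Y)\xi .
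$$
We estimate each term in two ways.

Proposition 3.2, with $s=l/(2n)$, gives $M_p(Y^l\xi)\le D^2e^{pl}$ for $0\le l\le n$. The recurrence $T_{k+1}=2yT_k-T_{k-1}$ shows that the coefficients of $T_k$ have modulus at most $3^k$. So (P1) gives
$$
M_p(\Omega^{(k)})\le(k+1)D^2e^{3pk}.\tag{3.3}
$$
On the other hand, the spectral theorem and Lemmas 3.3 and 3.4 give
$$
M_2(\Omega^{(k)})\le\pi_k\big(1+\|Y^{2n}\xi\|_2^2\big)\le4D^9e^{4\Phi}e^{-k^2/(2n)}.\tag{3.4}
$$

Since $p\le\alpha$, the number $\theta=(2\alpha-p)/(2-p)$ satisfies $\alpha/2\le\theta\le\alpha\le1/8$. Apply (P4) with $q=2\alpha$. The right side of (3.3) is at least one, and $(4D^9e^{4\Phi})^\theta\le2D^2e^{\Phi/2}$. Hence
$$
M_{2\alpha}(\Omega^{(k)})\le2D^4e^{\Phi/2}(k+1)\exp\Big(3pk-\frac{\alpha k^2}{4n}\Big).
$$
We have $4pk-\alpha k^2/(4n)\le16p^2n/\alpha$ for all $k$, and
$$
\sum_{k\ge0}(k+1)e^{-pk}=(1-e^{-p})^{-2}\le(m+1)^2 .
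$$
Summing over $k$ by (P1), we obtain
$$
e^\Phi\le2D^4(m+1)^2\,e^{\Phi/2}\,e^{16p^2n/\alpha}.
$$
Thus $\Phi\le2\log2+8\log D+4\log(m+1)+32p^2n/\alpha$. To finish, use $n\le\beta G+1$, $p\le2/m$ and $32p^2/\alpha\le4$. ∎

## 4. Windows on the lattice and the proof of Theorem 1.1

### 4.1. The bound for a general window

For $w:\Lambda\to[0,1]$, let $\operatorname{osc}_xw$ be the difference between the maximum and the minimum of $w$ on the sites of $\Lambda$ within distance $r$ of $x$.

**Proposition 4.1.** *Let $0<\alpha\le1/8$, let $m\ge2/\alpha$ be an integer, and suppose that $\operatorname{osc}_xw\le1/(3m)$ for all $x$. Then*
$$
S_\alpha(A)\le C\Big(\log m+\sum_{x\in\Lambda}|w(x)-1_A(x)|+\frac\beta{\alpha m}\sum_{x\in\Lambda}\operatorname{osc}_xw\Big).
$$

*Proof.* For $\vartheta\in[0,1)$ define the levels $t_j=\frac13+\frac{j-\vartheta}{3m}$, $1\le j\le m$. Put $t_0=-\infty$ and $t_{m+1}=\infty$. Take as layers the sets
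$$
\Lambda_j=\{x\in\Lambda:t_j\le w(x)<t_{j+1}\},\qquad0\le j\le m,
$$
where an empty layer carries the Hilbert space $\mathbb C$.

Call $h_x$ *split* if the interval $(\min w,\max w]$, taken over the sites within distance $r$ of $x$, contains one of $t_1,\dots,t_m$. This interval contains at most one level. A split term therefore acts on two consecutive layers, and every other term acts on a single layer.

For uniformly distributed $\vartheta$, the probability that $h_x$ is split is at most $3m\operatorname{osc}_xw$. Fix a $\vartheta$ for which the number of split terms is at most $3m\sum_x\operatorname{osc}_xw$.

Each $h_x$ acts on at most $\kappa=(2r+1)^\nu$ sites. Expand it in an orthogonal basis of products of single-site unitaries. The coefficients have $\ell^2$-norm at most one, and so $\ell^1$-norm at most $d^\kappa$. Thus $H$ has the form (3.1), with
$$
G\le3d^\kappa m\sum_x\operatorname{osc}_xw .
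$$

We have $|w-1_A|\ge1/3$ on the interior layers, and also on the symmetric difference of $\Lambda_0$ and $B$. Each of these two sets therefore has at most $3\sum_x|w(x)-1_A(x)|$ sites. This bounds $\log D$. By (P3) it also bounds the change in $\log M_{2\alpha}(\Omega)$ when the cut at $\Lambda_0$ is replaced by the cut at $B$, each site moved contributing at most $2\log d$. The result now follows from Theorem 3.1. ∎

### 4.2. Choosing the window

*Proof of Theorem 1.1.* By monotonicity in $\alpha$ we may assume that $\alpha\le1/8$. We may also assume that $|\partial A|\ge1$, since otherwise $A$ or $B$ is empty.

Extend $1_A$ to a periodic function $f$ on $\mathbb Z^\nu$ by reflections in the half-integer hyperplanes bounding $\Lambda$. A period cell $\Lambda'$ consists of $2^\nu$ copies of $\Lambda$. Decomposing a translation into unit steps gives
$$
\sum_{x\in\Lambda'}|f(x+z)-f(x)|\le2^\nu|z|_1|\partial A|,\qquad z\in\mathbb Z^\nu.\tag{4.1}
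$$

Let $m=\lceil\sqrt{\beta/\alpha}+2/\alpha\rceil$ and $L=6rm$. Let $w(x)$ be the average of $f(x+z)$ over $z\in\{0,\dots,L-1\}^\nu$. Then $w$ changes by at most $1/L$ along an edge, so $\operatorname{osc}_xw\le2r/L=1/(3m)$.

By (4.1), $\sum_{x\in\Lambda}|w(x)-1_A(x)|\le Cm|\partial A|$. As an average of translates of $f$, the function $w$ also satisfies (4.1), whence $\sum_x\operatorname{osc}_xw\le C|\partial A|$. Proposition 4.1 gives
$$
S_\alpha(A)\le C\Big(m+\frac\beta{\alpha m}\Big)|\partial A|\le C\Big(\sqrt{\beta/\alpha}+1/\alpha\Big)|\partial A| .
$$
The bound on $I(A:B)$ follows from (1.3). ∎

## 5. Chains that attain the exponent

We return to Example 1.5. Fix $b\ge7$, and put $N=2^b$ and $T=4b^2$. We shall store each label in $b$ qubits and implement each operator $-F_e$ as the effect of one revolution of a clock.

### 5.1. The construction

The chain has $N$ blocks of $b$ sites. Each site carries a data qubit, so the data space is $\mathcal D=(\mathbb C^N)^{\otimes N}$, with one factor for each block. There are two kinds of control register.

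**Clocks.** For $1\le e<N$, number the sites of blocks $e$ and $e+1$ by $1,\dots,2b$. A state of clock $e$ consists of a marker $i\in\{1,\dots,b\}$, a head $j\in\{1,\dots,2b\}$ and a direction. Its successor is given by
$$
\begin{aligned}
(i,j,\rightarrow)&\mapsto(i,j+1,\rightarrow)\quad(j<2b),&\qquad(i,2b,\rightarrow)&\mapsto(i,2b,\leftarrow),\\
(i,j,\leftarrow)&\mapsto(\tau_j(i),j-1,\leftarrow)\quad(j>1),&(i,1,\leftarrow)&\mapsto(i,1,\rightarrow).
\end{aligned}
$$
Here $\tau_j$ transposes $j-1$ and $j$ if $j\le b$, and is the identity otherwise.

A round trip of the head from $(i,1,\rightarrow)$ takes $4b$ steps and sends $i$ to $i+1$ modulo $b$. The states thus form a single cycle of length $T$. We number them $0,\dots,T-1$, starting from the *idle* state $0=(b,b,\leftarrow)$.

Each step acts on the data as follows.

* The step $(i,j,\rightarrow)\mapsto(i,j+1,\rightarrow)$ exchanges the qubits at $j$ and $j+1$.
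* The *closing step* $T-1\mapsto0$, which is $(b,b+1,\leftarrow)\mapsto(b,b,\leftarrow)$, multiplies by $-1$.
* All other steps act as the identity.

A rightward sweep shifts the $2b$ qubits cyclically by one place, and a revolution contains $b$ sweeps. So one revolution from the idle state applies $-F_e$.

**Tokens.** Block $i$ has a token at a position $z_i\in\{1,\dots,b\}$. A control configuration $\gamma$, with clock values $\gamma_e$ and token positions $z_i$, is *legal* if
$$
\gamma_e\ne0\ \Longrightarrow\ z_e=b\ \text{ and }\ z_{e+1}=1.\tag{5.1}
$$
In a legal configuration no two adjacent clocks are both running.

Let $\mathcal V$ be the graph of legal configurations. Its edges $\gamma\to\gamma'$ are the single clock steps and the token steps $z_i\mapsto z_i+1$. Write $u_{\gamma'\gamma}$ for the action of an edge on $\mathcal D$, which is the identity for token steps.

**Lemma 5.1.** *There is a Hamiltonian $H$ with $d=288$ and $r=1$, whose terms are non-negative with norms bounded by an absolute constant, that has the following properties. The legal subspace $\ell^2(\mathcal V)\otimes\mathcal D$ is invariant. On its orthogonal complement $H\ge1$, and on the legal subspace*
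$$
\langle\psi,H\psi\rangle=\sum_{\gamma\to\gamma'}\|\psi(\gamma')-u_{\gamma'\gamma}\psi(\gamma)\|^2 .
$$

*Proof.* Record a position along a track by a word $\mathtt{L}\cdots\mathtt{L}\bullet\mathtt{R}\cdots\mathtt{R}$, using an arrow in place of $\bullet$ for a head. Use one track for tokens, one for markers, and one each for the heads of the even and the odd clocks. Unused portions of tracks carry a prescribed symbol. Including the data qubit, $d=2\cdot3\cdot3\cdot4\cdot4=288$.

Correctly formed words are characterised by position-dependent conditions on pairs of neighbouring sites. Whether clock $e$ is idle can be read from the last site of block $e$, so (5.1) is also such a condition. For each pair of neighbouring sites, include in $H$ the projection onto the forbidden patterns.

A step of a given register from a given position and direction changes at most two neighbouring sites. In a legal configuration, the availability of this step, or of its reverse, can be read from at most three consecutive sites that include the changed ones. Indeed, (5.1) restricts only steps into or out of the idle state and token steps at the ends of a block. All of these occur next to the relevant block boundary.

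For each such step, let $(a,a')$ run over the pairs of control patterns that occur on these sites before and after it, and let $u$ be the corresponding action on the data. Include in $H$ the term $J^*J$, where
$$
J=\langle a'|\otimes1-\langle a|\otimes u .
$$
There are boundedly many such terms at each site. Replacing $a$ by $a'$, or conversely, preserves legality, and each edge of $\mathcal V$ arises exactly once. The assertions follow. ∎

Dividing $H$ by an absolute constant puts it in the form (1.2). This affects only the constants below, so we work with $H$ itself.

### 5.2. Comparison with the exchange chain

For $\gamma\in\mathcal V$, let $U(\gamma)$ be the product, over all clocks, of the data operations performed in going from $0$ to $\gamma_e$. Running clocks act on disjoint blocks, so $U(\gamma)$ is a well-defined permutation of the qubits.

The substitution $\psi(\gamma)=U(\gamma)\varphi(\gamma)$ transforms the legal part of $H$ into a unitarily equivalent operator $\tilde H$. Its quadratic form is the sum over edges of the squared *defects*. The defect of an edge is
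$$
\|\varphi(\gamma')+F_e\varphi(\gamma)\|\ \text{ for a closing step of clock }e,\qquad\|\varphi(\gamma')-\varphi(\gamma)\|\ \text{ otherwise.}\tag{5.2}
$$
In particular, the constant function whose value is the antisymmetric vector has energy zero. Moreover, $\tilde H$ commutes with every permutation of the $N$ labels, applied to all blocks simultaneously.

**Lemma 5.2.** $1\otimes K\le240\,T^3\tilde H$.

*Proof.* Given $\gamma$ and $e$, take the following walk in $\mathcal V$.

1. Wind back to $0$ those of the clocks $e-1,e,e+1$ that are running. There are at most two.
2. Move $z_e$ to $b$ and $z_{e+1}$ to $1$, and call the resulting configuration $\gamma^*$.
3. Take clock $e$ through one revolution.

This walk has at most $4T$ steps and uses no edge more than twice. By (5.2), the sum of the defects along the revolution bounds $\|(1+F_e)\varphi(\gamma^*)\|$. The sum of the earlier defects bounds $\|\varphi(\gamma)-\varphi(\gamma^*)\|$. Hence $\|(1+F_e)\varphi(\gamma)\|$ is at most twice the sum of all the defects along the walk. Its square is at most $16T$ times the sum of their squares.

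The walk changes only the five registers $\gamma_{e-1},z_e,\gamma_e,z_{e+1},\gamma_{e+1}$. By (5.1), these have at most $(T+b)^2+T\le5T^2$ joint values. A given edge can occur for at most three values of $e$, so it occurs in at most $15T^2$ walks. Therefore
$$
2\langle\varphi,(1\otimes K)\varphi\rangle=\sum_{\gamma,e}\|(1+F_e)\varphi(\gamma)\|^2\le16T\cdot2\cdot15T^2\,\langle\varphi,\tilde H\varphi\rangle.\qquad∎
$$

### 5.3. Proof of Theorem 1.3

**Proposition 5.3.** *Let $A$ consist of the first $N/2$ blocks. There is an absolute constant $C_1\ge1$ such that $I(A:B)\ge N/20$ whenever $\beta\ge C_1N^2b^7$.*

*Proof.* Measure every site in the standard basis. The ground state energy is zero, so the probability $\eta$ of an illegal outcome is at most $d^{Nb}e^{-\beta}$. For large $C_1$ this is at most $e^{-N}$.

Given a legal outcome with control configuration $\gamma$, undo $U(\gamma)$ on the measured data to obtain labels $a_1,\dots,a_N$. Conditionally on legality, the law of $(\gamma,a_1,\dots,a_N)$ is the diagonal of the Gibbs state of $\tilde H$. It is therefore invariant under permutations of the set of labels.

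The partition function of $\tilde H$ is at least one. So $\beta$ times its mean energy is at most the entropy of its Gibbs state, which is at most $Nb\log d$. By (1.4) and Lemma 5.2, the number $\mathsf s$ of distinct labels satisfies
$$
\mathbb E[N-\mathsf s\mid\text{legal}]\le4N^2\cdot240\,T^3\cdot\frac{Nb\log d}\beta\le\frac N{100}\tag{5.3}
$$
if $C_1$ is large enough.

The label $a_i$ depends only on the outcomes in blocks $i-1,i,i+1$. Hence the sets
$$
L_A=\{a_i:i\le N/2-1\},\qquad L_B=\{a_i:i\ge N/2+2\}
$$
are functions of the outcomes in $A$ and in $B$ respectively. We define either set to be empty if the outcome on its side is not the restriction of a legal one.

Let $P$ be the joint law of $(L_A,L_B)$, and let $Q$ be the product of its marginals. Let $\mathcal E$ be the event $|L_A\cup L_B|\ge0.9N$. For legal outcomes $|L_A\cup L_B|\ge\mathsf s-2$. Since $N\ge128$, (5.3) and Markov's inequality give
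$$
P(\mathcal E)\ge\tfrac45(1-\eta)\ge\tfrac34 .
$$

To estimate $Q(\mathcal E)$, fix $L_B$ and enlarge it to a set of size $N/2$. Conditionally on legality, $L_A$ is uniformly distributed given its size, so it can be enlarged to a uniformly random set of size $N/2$. On $\mathcal E$ the enlarged sets meet in at most $0.1N$ points, whereas their mean intersection is $N/4$.

By Hoeffding's inequality for sampling without replacement [8], a count based on $k$ draws falls at least $t$ below its mean with probability at most $e^{-2t^2/k}$. Taking $k=N/2$ and $t=0.15N$, we get
$$
Q(\mathcal E)\le\eta+e^{-0.09N}\le2e^{-0.09N}.
$$
The data processing inequality for relative entropy now gives
$$
I(A:B)\ge P(\mathcal E)\log\frac1{Q(\mathcal E)}-\log2\ge\tfrac34(0.09N-\log2)-\log2\ge\frac N{20}.\qquad∎
$$

*Proof of Theorem 1.3.* Choose the largest $b$ with $C_14^bb^7\le\beta$. For large $\beta$ we have $b\ge7$ and $N\ge c\sqrt\beta(\log\beta)^{-7/2}$, which settles the case $\nu=1$. For $\nu>1$, fill a box with non-interacting copies of the chain, parallel to the first axis. The mutual information is additive over the copies, and their number is $|\partial A|$. ∎

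### 5.4. Proof of Theorem 1.4

We show that $H$ has a unique ground state and a gap of at least $cN^{-2}b^{-6}$. On the illegal subspace $H\ge1$. By (5.2), $\tilde H$ commutes with the projection onto antisymmetric data, so two sectors remain.

*Data orthogonal to the antisymmetric vector.* By Frobenius' formula, $\sum_{i<j}F_{ij}$ acts on the isotypic component of a Young diagram as the sum of the contents of that diagram. This sum is $-\binom N2$ for the single column, and at least $N-\binom N2$ for every other diagram. So (1.4) gives $K\ge1/(2N^2)$ in this sector. Lemma 5.2 then gives $\tilde H\ge cN^{-2}b^{-6}$.

*Antisymmetric data.* Here $\tilde H$ is the graph Laplacian of $\mathcal V$, and we use the method of canonical paths. Join any $\gamma$ to any $\gamma'$ in $N$ stages. In stage $i$, wind clock $i$ back to $0$, move token $i$ to its position in $\gamma'$, and advance clock $i-1$ to its value in $\gamma'$. Non-existent clocks are skipped. Every configuration on this path is legal, and the path has length at most $3TN$.

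An edge can occur in at most two stages. An edge in stage $i$ records the registers of $\gamma'$ to the left of clock $i-1$, and those of $\gamma$ to the right of clock $i$. Form a second configuration from $\gamma$ to the left of clock $i$ and $\gamma'$ to its right, with clock $i$ idle. This configuration is legal. Together with the edge, it determines $(\gamma,\gamma')$ apart from the values of clocks $i-1,i$ and token $i$.

Each edge is thus used at most $2(T^2b)^2|\mathcal V|$ times in total. For $f$ of mean zero, the Cauchy–Schwarz inequality gives
$$
\|f\|^2=\frac1{2|\mathcal V|}\sum_{\gamma,\gamma'}|f(\gamma)-f(\gamma')|^2\le3T^5b^2N\,\langle f,\tilde Hf\rangle .
$$
So the kernel is one-dimensional. The gap in this sector is at least $c/(Nb^{12})$, which is at least $c'N^{-2}b^{-6}$ because $N=2^b$.

The ground state is annihilated by every term of $H$, so $H$ is frustration-free. Letting $\beta\to\infty$ in Proposition 5.3 shows that its half-chain entropy, which is half its mutual information, is at least $N/40$. It remains to choose the largest $b$ for which our lower bound on the gap is at least $\delta$. ∎

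## 6. Open problems and further directions

1. *Is a logarithm needed?* Theorems 1.1 and 1.3 fix the exponent, but they differ by a factor $(\log\beta)^{7/2}$. We do not know whether $c\sqrt\beta$ is attained with bounded local dimension.

2. *What happens for translation-invariant chains?* The interaction in §5 has a period that grows like $\log\beta$. We do not know whether one translation-invariant interaction can attain the exponent $1/2$.

3. *What is the optimal exponent for gapped ground states?* By Theorem 1.4 and [2], the power of $1/\delta$ lies between $1/2$ and $1$.

4. *Can the approximation in Corollary 1.2 be computed efficiently?* Our proof gives existence only, since the state $\sigma$ in Lemma 3.3 is defined in terms of $\rho$. It is natural to seek a polynomial-time algorithm for the whole range $\beta\le(\log\ell)^2$.
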